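\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newtheorem{Ex}{Example}

\newcommand{\Ce}{{\mathbb C}}
\newcommand{\Qu}{{\mathbb Q}}
\newcommand{\Af}{{\mathbb A}}
\newcommand{\I}{{\mathbb I}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\Sm}{{\mathcal S}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\LL}{{\mathcal L}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\Or}{{\mathbb O}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\gd}{\check{\mathfrak g}}
\newcommand{\Gd}{\check G}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\bu}{\bullet}
\newcommand{\Dgood}{D_{\infty/2}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sgn}{sgn}

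\begin{document}
\title[Cohomology of small quantum groups]{On ordinary and semi-infinite cohomology of small quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the cohomology ring of a small quantum group is the ring of functions on a finite cover of an explicit nilpotent orbit, and that its semi-infinite cohomology is a local cohomology module of that ring. The root of unity $q$ may have even order, small order, or order divisible by bad primes; we only ask that the order of $q^2$ exceed the lacing number.
\end{abstract}
\maketitle

\section{Introduction}
Cohomology of the small quantum group $u_q=u_q(\g)$ was computed by Ginzburg and Kumar \cite{GK} for $q$ of odd order greater than the Coxeter number: it is the ring of functions on the nilpotent cone. In the same range Arkhipov \cite{Ar} proved Feigin's conjecture, which describes semi-infinite cohomology of $u_q$ as cohomology of the nilpotent cone with support in a maximal nilpotent subalgebra $\n$. The categorical description of semi-infinite Ext's in \cite{B1}, \cite{BP} was devised to explain this answer.

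Here we find the form taken by both theorems at a general root of unity. Let $l$ be the order of $q^2$, and assume only that $l>m$, where $m\in\{1,2,3\}$ is the lacing number of $\g$. Let $\gd$ be the target of the quantum Frobenius map, and let $\I$ be the trivial module. We prove that
\begin{equation}\label{eq}
\Ext^\bu(\I,\I)\cong \O(\tilde\Or),\qquad
\Ext^{\infty/2+\bu}(\I,\I)\cong H^d_\n\bigl(\O(\tilde\Or)\bigr)[-d].
\end{equation}
In these formulas $\tilde\Or$ is a finite cover of a nilpotent orbit $\Or\subset\gd$ of dimension $2d$. The orbit is the one whose Springer representation is generated by the product of the positive roots $\alpha$ with $q^{2(\rho,\alpha)}=1$. We also treat all other blocks. For each of them we find the support of the simple modules, and express semi-infinite Ext's between simple modules as local cohomology in a single degree. The Ext algebra of the principal block turns out to be a noncommutative crepant resolution of $\operatorname{Spec}\O(\tilde\Or)$. See Theorem \ref{teorem}.

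The closest earlier result is due to Bendel, Nakano, Parshall and Pillen \cite{BNPP}. They found $\Ext^\bu(\I,\I)$ as a module, and in most cases as a ring, when the order of $q$ is odd and is not a bad prime (and is prime to $3$ for $G_2$). Their proof uses case by case computations and the cotangent bundle of a partial flag variety. In general no such variety is available, because $\Or$ can be rigid (Example \ref{ex}). Supports of simple modules for odd order above the Coxeter number were studied in \cite{DNP}.

\medskip

Our argument is uniform, and it does not start from a candidate for the answer. We use factorizable sheaves \cite{BFS} to put Frobenius weights on Ext groups. As in \cite{BGS}, purity gives a Koszul grading (for regular blocks such a grading is known from \cite{AJS}). The Ext algebra of a block is then homologically homogeneous in the sense of \cite{BH}, and this forces $\Ext^\bu(\I,\I)$ to be a normal domain. Such a domain is automatically the ring of functions on a cover of an orbit. Finally, we recognize the orbit by comparing characters with a primitive quotient of $U(\gd)$.

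\section{Algebraic preliminaries: the small quantum group}
Let $\g$ be a simple Lie algebra over $\Ce$, with roots $\Phi$, simple roots $\alpha_i$, root lattice $Q$ and Weyl group $W$. Short roots have $(\alpha,\alpha)=2$. Put $n=|\Phi^+|$.

{\it We assume throughout that $l>m$.} This excludes only $q^2=1$, the case $l=2$ in types $B,C,F,G$, and the case $l=3$ in type $G$. Let $l_\alpha$ be the order of $q^{(\alpha,\alpha)}$, and put $\alpha^*=l_\alpha\alpha$. The $\alpha^*$ form an irreducible root system with Weyl group $W$; let $Q^*$ be its root lattice.

Fix a lattice $X$ between $Q$ and the weight lattice, and a root of $q$ which makes $b(\lambda,\mu)=q^{(\lambda,\mu)}$ a bicharacter of $X$. Set
$$\Gamma=\{\nu\in X\mid b(\nu,\nu)=1,\ b(\nu,X)^2=1\}\supset Q^*.$$
Let $\Gd$ be the group with character lattice $\Gamma$ and roots $\alpha^*$. We identify its Lie algebra $\gd$ with $\gd^*$, and denote its nilpotent cone by $\N$. For $\lambda\in X$ put
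$$\Phi_\lambda=\{\alpha\in\Phi\mid q^{2(\lambda+\rho,\alpha)}=1\},\qquad
d_\lambda=|\Phi^+\setminus\Phi_\lambda|.$$

Let $\CC$ be the category of finite dimensional $X$-graded $u_q$-modules, where $K_i$ acts in weight $\lambda$ by $q^{(\lambda,\alpha_i)}$. Let $u^+\subset u_q$ be the subalgebra generated by the $E_i$. For $\lambda\in X$ we have the simple module $L(\lambda)$, its projective cover $P(\lambda)$, the baby Verma module $\Delta(\lambda)$ and its dual $\nabla(\lambda)$. For $\nu\in\Gamma$ the module $L(\nu)=\I_\nu$ is one dimensional. We will use the following known facts.

\medskip

(1) {\it Highest weights} (\cite{AJS}; see \cite{Va} for arbitrary $q$). Projective objects of $\CC$ are injective, and are filtered by baby Verma modules. There is a duality which fixes $L(\lambda)$ and exchanges $\Delta(\lambda)$ with $\nabla(\lambda)$. We have $\Ext^i_\CC(\Delta(\lambda),M)=H^i(u^+,M)_\lambda$. For $M=\nabla(\mu)$ this space is $\Ce$ if $i=0$, $\lambda=\mu$, and is zero otherwise. Highest weights of simple modules in one block are conjugate under the $\rho$-shifted action of $W\ltimes Q^*$.

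(2) {\it Intertwining operators} (same references). For each $\mu$ there is a chain
$$\Delta(\mu)=\Delta_0\to\Delta_1\to\dots\to\Delta_n=\nabla(\mu)$$
with nonzero composition and with $\dim\Hom(\Delta_{k-1},\Delta_k)=1$. Each $\Delta_k$ is obtained from a baby Verma module $\Delta(\mu')$ by an autoequivalence of $\CC$, coming from Lusztig's braid group action. Exactly $d_\mu$ of the arrows are not invertible. The image of such an arrow corresponds to the submodule of $\Delta(\mu')$ generated by a singular vector $F_i^av$, where $v$ is the highest vector and $0<a<l_{\alpha_i}$.

(3) {\it Quantum Frobenius} (\cite{L}, \cite{AG}; see \cite{Ne} for arbitrary $q$). The category $\operatorname{Rep}G_q$ of integrable $X$-graded modules over Lusztig's divided power algebra contains $\operatorname{Rep}\Gd$ as a central Tannakian subcategory. Its de-equivariantization $\Sm$ is a finite braided tensor category with a $\Gd$-action. It is also the de-equivariantization of $\CC$ by the objects $\I_\nu$. Thus simple objects of $\Sm$ are indexed by $X/\Gamma$, and for $M,M'\in\CC$ we have
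$$\Ext^\bu_\Sm(M,M')=\bigoplus_{\nu\in\Gamma}\Ext^\bu_\CC(M\otimes\I_\nu,M').$$
If $M,M'$ come from $\operatorname{Rep}G_q$, this is the weight decomposition of a rational $\Gd$-module, and
$$\Hom_{\Gd}(V,\Ext^i_\Sm(M,M'))=\Ext^i_{G_q}(V\otimes M,M').$$

(4) {\it The De Concini--Kac form} (\cite{DK}; see \cite{An} for arbitrary $q$). Multiplying $E_i,F_i$ by characters of $X$, we can replace the braiding matrix $q^{(\alpha_i,\alpha_j)}$ by the matrix $q_{ij}$ with the same diagonal, with $q_{ij}=q^{2(\alpha_i,\alpha_j)}$ for $i<j$, and with $q_{ij}=1$ for $i>j$. The new bicharacter of $Q$ is trivial on $Q^*$ in either variable. The new generators $e_i,f_i$, together with idempotents indexed by $X/Q^*$, generate a finite dimensional algebra $\bf u$, whose compatibly $X$-graded modules form $\CC$. Dropping the relations $e_\alpha^{l_\alpha}=f_\alpha^{l_\alpha}=0$ gives an algebra $\bf U$ of finite global dimension. It is finite and free over the central polynomial ring generated by $z_\alpha=e_\alpha^{l_\alpha}$ and $z_{-\alpha}=f_\alpha^{l_\alpha}$, $\alpha>0$. The same holds for the positive Borel subalgebra of $\bf U$ and the elements $z_\alpha$, $\alpha>0$.

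\medskip

From now on $\Ext$ without a subscript is taken in $\Sm$, and a block is a block of $\Sm$. The group $\Gd$ has no nontrivial finite quotients, so it fixes the isomorphism class of each simple object. We set
$$H=\Ext^\bu(\I,\I).$$
This is a graded commutative algebra with a rational $\Gd$-action. Its even part acts centrally on all Ext groups through the tensor product.

\begin{Rem}
Take $X=Q$. If $q$ has odd order, then $H$ is the cohomology ring of the Hopf algebra $u_q$. For any $q$, the latter ring is the sum of the weight spaces $H_\nu$ with $b(\nu,Q)=1$, that is, the ring of invariants in $H$ of a finite subgroup of the maximal torus of $\Gd$.
\end{Rem}

\begin{Lem}\label{ss}
For $M,M'\in\CC$ there is a convergent spectral sequence
$$\bigoplus_{\tau\in X}\ \bigoplus_{a+c=i}\Ext^a_\CC(M,\nabla(\tau))\otimes
\Ext^c_\CC(\Delta(\tau),M')\ \Longrightarrow\ \Ext^i_\CC(M,M').$$
It is compatible with autoequivalences of $\CC$ which fix all simple objects.
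\end{Lem}

\begin{proof}
Extend the height function linearly to $X$. Filter a projective module $P$ by the sums of images of all maps $P(\tau)\to P$ with $\tau$ of height at least $h$. By (1), this filtration is finite, and its subquotients are the sums of $\Delta(\tau)\otimes\Hom_\CC(P,\nabla(\tau))^*$ over $\tau$ of a given height. The filtration is functorial, and is preserved by the autoequivalences in question. Apply it to a projective resolution of $M$, and take $\Hom$ to an injective resolution of $M'$.
\end{proof}

\begin{Lem}\label{fg}
There are classes $x_\alpha\in H^2$ of weight $-\alpha^*$, $\alpha\in\Phi$, with the following properties.

a) $\Ext^\bu(M,M')$ is finite over $\Ce[x_\alpha\mid\alpha\in\Phi]$ for all $M,M'\in\CC$.

b) $H^\bu(u^+,M)$ is finite over $\Ce[x_\alpha\mid\alpha>0]$ for all $M\in\CC$.

c) Each weight $\alpha^*$ has multiplicity one in $H^2$.
\end{Lem}

\begin{proof}
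The deformation $\bf U$ of $\bf u$ gives Hochschild classes $\chi_\alpha$ of degree $2$, dual to the $z_\alpha$. For a finite flat central deformation of finite global dimension, Ext groups between finite dimensional modules over the special fiber are finite over the ring generated by these classes. This is Gulliksen's theorem; for the noncommutative version see \cite{NP}. Let $x_\alpha$ be the value of $\chi_\alpha$ on $\I$.

The grading shift of $\bf u$-modules by $\nu\in Q^*$ is isomorphic to the functor $\otimes\,\I_\nu$. Indeed, the two differ by a substitution $E_i\mapsto t_iE_i$, $F_i\mapsto t_i^{-1}F_i$, which is conjugation by a character of $X$. So on each homogeneous component of $\Ext^\bu(\I,M)$ the operator $\chi_\alpha$ is a nonzero multiple of $x_\alpha$. Since $\Gamma/Q^*$ is finite and $\CC$ is rigid, we get (a). The same argument for the Borel subalgebra gives (b).

Since $H^2$ is a $\Gd$-module, it suffices to check (c) for the weight $-\alpha_i^*$. The restriction of $x_{\alpha_i}$ to the truncated polynomial ring generated by $e_i$ is the class of its deformation $\Ce[e_i]$. Hence $x_{\alpha_i}\ne0$. Now apply Lemma \ref{ss} to $\Ext^2_\CC(\I,\I_{\alpha_i^*})$. The term $(a,c)=(2,0)$ vanishes, since it requires $\tau=\alpha_i^*$ and $\tau\leq0$. The term $(1,1)$ vanishes, since it requires both $-\tau$ and $\alpha_i^*-\tau$ to be simple roots. The term $(0,2)$ is dual to the space of defining relations of $u^+$ of weight $\alpha_i^*$, which is spanned by a power of $E_i$.
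\end{proof}

\section{Geometric preliminaries: weights on Ext groups}
For $\nu=\sum n_i\alpha_i$ with $n_i\geq0$, let $\Af^\nu=\prod\operatorname{Sym}^{n_i}\Af^1$ be the space of colored divisors of degree $\nu$. Its open part of multiplicity free divisors carries a rank one local system with the following monodromy. A full turn of a point of color $i$ around a point of color $j\ne i$ acts by $q^{2(\alpha_i,\alpha_j)}$, and a half turn of two points of color $i$ acts by $-q^{(\alpha_i,\alpha_i)}$. Let $\Omega_\nu$ be its intermediate extension.

For $\lambda\in X$ let $C^\lambda$ be the ind-scheme of $X$-valued divisors of the form $\mu\cdot0-D$, where $\mu\in X$, $D\in\Af^{\mu-\lambda}$. Let $i_\lambda$ be the imbedding of the point $\lambda\cdot0$. Consider the open part of $\Af^\nu\times C^\lambda$ where the first divisor avoids $0$ and the support of the second one. Subtraction is an \'etale map from it to $C^{\lambda-\nu}$. It carries a rank one local system $\K$, for which a turn of a point of color $i$ around a point with coefficient $\kappa$ acts by $q^{-2(\alpha_i,\kappa)}$.

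A {\it factorizable sheaf} is a family of perverse sheaves $\M_\lambda$ on $C^\lambda$, with isomorphisms between the pull-back of $\M_{\lambda-\nu}$ and $(\Omega_\nu\boxtimes\M_\lambda)\otimes\K$ on these open parts. The isomorphisms are required to be associative with respect to the similar ones for $\Omega$. The last fact we need about $\CC$ is this.

\medskip

(5) {\it The category $\CC$ is equivalent to the category of factorizable sheaves of finite length. The modules $\Delta(\mu)$, $\nabla(\mu)$, $L(\mu)$ correspond to the $!$, $*$ and intermediate extensions of the sheaves $\Omega_{\mu-\lambda}\otimes\K$ from the loci where the coefficient at $0$ equals $\mu$.}

\medskip

This is the main theorem of \cite{BFS}. We use it in the form given in \cite{GL}, which allows all $q$ with $l_\alpha>1$; see also \cite{KS} for the relation between $\Omega$ and $u^+$.

Fix a prime $p$ and an isomorphism $\overline\Qu_p\cong\Ce$. The sheaves $\M_\lambda$ are iterated extensions of intermediate extensions of local systems with finite monodromy. By \cite{BBD}, 6.1, these sheaves and their factorization isomorphisms may be regarded as \'etale $\overline\Qu_p$-sheaves and morphisms on varieties over $\overline\Qu$.

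Our rank one local systems are products of Kummer sheaves, pulled back along discriminants and resultants. Their orders divide a fixed even integer $N$. The structure isomorphisms between them are scalar multiples of those given by multiplicativity of discriminants and resultants. Hence $\Omega$, $\K$ and their structure isomorphisms are defined over the cyclotomic field $F=\Qu(\mu_{2N})$.

Choose a prime of $F$ which does not divide $pN$. Let $r$ be the order of its residue field, and let $\sigma\in\operatorname{Gal}(\overline\Qu/F)$ be a geometric Frobenius element at this prime. By (5), $\sigma^*$ gives a $\Ce$-linear autoequivalence of $\CC$. We rescale the isomorphism $\sigma^*\Omega_\nu\cong\Omega_\nu$ by the Tate twist $(\dim\Af^\nu/2)$; this respects factorization. It yields isomorphisms $\sigma^*M\cong M$ for $M=\Delta(\mu),L(\mu),\nabla(\mu)$, compatible with the maps between these modules. So $\sigma$ acts on Ext groups between them. A space is {\it pure of weight $i$} if all eigenvalues of $\sigma$ on it have absolute value $r^{i/2}$.

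The next Lemma is an instance of pointwise purity. For related sheaves on configuration spaces, Frobenius weights were used in \cite{Sa}.

\begin{Lem}\label{pure}
The spaces $\Ext^i_\CC(\Delta(\lambda),L(\mu))$, $\Ext^i_\CC(L(\mu),\nabla(\lambda))$ and $\Ext^i_\CC(L(\lambda),L(\mu))$ are pure of weight $i$.
\end{Lem}

\begin{proof}
The functors $T^i(M)=H^i(i_\lambda^!\M_\lambda)$, $i\geq0$, form a $\delta$-functor on $\CC$. By (5), $T^i(\nabla(\tau))$ is $\Ce$ for $i=0$, $\tau=\lambda$, and is zero otherwise. Injective objects are filtered by the $\nabla(\tau)$, so $T^i$ is the $i$-th derived functor of $T^0$. The left exact functor $T^0$ vanishes on almost all indecomposable injectives, hence is represented by an object of $\CC$. This object has the same Ext groups to all $\nabla(\tau)$ as $\Delta(\lambda)$. It is therefore free on one generator of weight $\lambda$ over the subalgebra generated by the $F_i$, so it is $\Delta(\lambda)$. Together with the dual argument this gives
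$$\Ext^i_\CC(\Delta(\lambda),M)=H^i(i_\lambda^!\M_\lambda),\qquad
\Ext^i_\CC(M,\nabla(\lambda))=H^{-i}(i_\lambda^*\M_\lambda)^*.$$
The two actions of $\sigma$ on either of these universal $\delta$-functors can differ only by a scalar. Taking $M=L(\lambda)$, $i=0$, we see that they agree.

Let $M=L(\mu)$. We may assume $\mu>\lambda$. Put $k=\dim\Af^{\mu-\lambda}$. Then $\M_\lambda$ is the intermediate extension to $\Af^{\mu-\lambda}$ of $\LL[k](k/2)$, where $\LL$ is a product of Kummer sheaves. Let $Y$ be the minimal wonderful model of the arrangement $\{z_a=0\}$, $\{z_a=z_{a'}\}$ in $\Af^k$, and let $f:Y\to\Af^k\to\Af^{\mu-\lambda}$ be the natural proper map. The variety $Y$ is the total space of a line bundle over $Y_0=\overline M_{0,k+2}$, and $Y_0$ is the reduced fiber of $f$ over the origin. It is smooth over $\mathbb Z$, and its boundary is a relative normal crossings divisor.

Let $\LL'$ be the intermediate extension of $f^*\LL[k](k/2)$ to $Y$. It extends as a local system across the boundary components with trivial monodromy, and it extends cleanly across the others. Thus $\LL'|_{Y_0}$ is either zero, or the clean extension of a tame local system of finite order, shifted by $[k](k/2)$. We have good reduction at our prime, for every $k$. So Deligne's theorem shows that $H^i(Y_0,\LL')$ is pure of weight $i$.

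The sheaf $\M_\lambda$ is a $\sigma$-equivariant summand of ${}^pH^0(f_*\LL')$. By the decomposition theorem, the perverse spectral sequence for the stalk of $f_*\LL'$ degenerates. Hence $H^i(i_\lambda^*\M_\lambda)$ is a subquotient of $H^i(Y_0,\LL')$, and is pure of weight $i$. The same argument for $\LL^{-1}$, with Verdier duality, shows that $H^i(i_\lambda^!\M_\lambda)$ is pure of weight $i$. This proves the first two claims. The third follows from them by Lemma \ref{ss}.
\end{proof}

Let $A$ be the locally unital algebra of homomorphisms between the $P(\lambda)$, so that $\CC$ is the category of finite dimensional $A$-modules.

\begin{Prop}\label{kos}
a) The algebra $A$ has a grading which splits its radical filtration. Grade $L(\lambda)$, $\Delta(\lambda)$, $\nabla(\lambda)$ so that the factor $L(\lambda)$ has degree $0$. Then the spaces of Lemma \ref{pure} are concentrated in internal degree $i$. In particular, $A$ is Koszul.

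b) Let $D(\lambda)$ be the top degree of $P(\lambda)$. Then $D(\lambda)$ is constant on each block, and $D(\lambda)\leq2d_\lambda$.
\end{Prop}

\begin{proof}
a) We follow \cite{BGS}, \S4.4. Lift the isomorphisms $\sigma^*L(\lambda)\cong L(\lambda)$ to projective covers. This gives an automorphism of $A$ which induces $\sigma^*$. Let $A_j$ be the sum of its generalized eigenspaces of weight $-j$. The space $\rad A/\rad^2A$ is dual to $\Ext^1$ between simple modules, so it has weight $-1$. Hence $\rad^jA/\rad^{j+1}A$ has weight $-j$, and the $A_j$ form a grading which splits the radical filtration. The internal degree on Ext groups is their weight, so Lemma \ref{pure} gives the rest.

b) By (a), the grading of any graded module with simple head splits its radical filtration. In particular, $D(\lambda)+1$ is the Loewy length of $P(\lambda)$, and it depends only on $\lambda$ modulo $\Gamma$.

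If $\Ext^1_\CC(L(\lambda),L(\mu))\ne0$, there is a nonzero map $P(\mu)\to P(\lambda)$ of degree $1$. Its image contains the socle of $P(\lambda)$, so it is nonzero in degree $D(\lambda)-1$. It cannot be an imbedding, since $P(\mu)$ is injective. So it kills the socle of $P(\mu)$, which is the component of top degree. Thus $D(\lambda)\leq D(\mu)$. Duality gives the opposite inequality, so $D$ is constant on a block.

Now consider the chain in (2). Each $\Delta_k$ is the quotient of an indecomposable projective by the images of all maps from some family of indecomposable projectives, because this is true for baby Verma modules. So $\Delta_k$ is graded; we place its head in degree $0$. The arrows are homogeneous, since they span their Hom spaces. The invertible ones have degree $0$.

We claim that the other arrows have degree $1$. As the radical filtration is preserved by autoequivalences, it suffices to show that the singular vector $F_i^av\in\Delta(\mu')$ does not lie in $\rad^2\Delta(\mu')$. Its weight $\tau$ has multiplicity one, and is a maximal weight of $\rad\Delta(\mu')$. So there is an element of
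$$\Hom_\CC(\rad\Delta(\mu'),\nabla(\tau))=\Ext^1_\CC(L(\mu'),\nabla(\tau))$$
which is nonzero on this vector. By (a) it has internal degree $1$. Hence the unique factor $L(\tau)$ of $\Delta(\mu')$ lies in degree $1$, as claimed.

The composition of the chain thus has degree $d_\mu$, and its image is the socle of $\nabla(\mu)$. So $\nabla(\mu)$ has Loewy length $d_\mu+1$, and by duality so does $\Delta(\mu)$. Finally, $P(\lambda)$ has a graded filtration with subquotients $\Delta(\mu)\otimes\Hom_\CC(P(\lambda),\nabla(\mu))^*$. With the normalization of (a), both factors lie in degrees from $0$ to $d_\mu$. Since $d_\mu=d_\lambda$ by (1), we get $D(\lambda)\leq2d_\lambda$.
\end{proof}

\section{Recollection of $\Ext^{\infty/2+\bu}$ and cohomology with support}
The algebra $\bf u$, graded by height, satisfies the assumptions of \cite{B1}, and the constructions and proofs given there respect the finer grading by $X$. Let $\Dgood\subset D^b(\CC)$ be the triangulated subcategory generated by modules which are projective over $u^+$. By \cite{B1}, Theorem 1, the space $\Ext_\CC^{\infty/2+i}(M,M')$ is the space of morphisms from $M$ to $M'[i]$ through $\Dgood$. As for ordinary Ext's, we write
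$$\Ext^{\infty/2+i}(M,M')=\bigoplus_{\nu\in\Gamma}\Ext_\CC^{\infty/2+i}(M\otimes\I_\nu,M').$$
Denote the classes $x_\alpha$, $\alpha>0$, by $x_1,\dots,x_n$. The two Lemmas below develop the approach of \cite{BP}, \S6.

\begin{Lem}\label{semi}
For $M,M'\in\CC$ there is a spectral sequence
$$H^i_{(x_1,\dots,x_n)}\bigl(\Ext^\bu(M,M')\bigr)^j\ \Longrightarrow\
\Ext^{\infty/2+i+j}(M,M').$$
\end{Lem}

\begin{proof}
Let $P^\bu$ be a projective resolution of $\I$. Represent $x_k$ by a homogeneous chain endomorphism of $P^\bu$ in $\Sm$, and let it act on the $k$-th factor of $(P^\bu)^{\otimes n}\otimes M$. We get $n$ commuting operators on a projective resolution of $M$. Let $K_s\in D^b(\CC)$ be the Koszul complex of their $s$-th powers. The $K_s$ form an inverse system, with compatible maps $M\to K_s$. The stable Koszul complex gives a spectral sequence with the required initial term, which converges to $\varinjlim_s\Ext^\bu(K_s,M')$. This holds for all $M'\in D^b(\CC)$.

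Each $x_k$ acts nilpotently on $K_s$. By Lemma \ref{fg}(b), $H^\bu(u^+,K_s)$ is finite dimensional. Since $u^+$ is a local Frobenius algebra, $K_s$ is perfect over $u^+$. Truncating a projective resolution, we see that $K_s\in\Dgood$.

Any $Z\in\Dgood$ has an injective resolution in which the heights of weights are bounded below (\cite{B1}, Lemma 4). The weights of the $x_k$ have negative height, so the $x_k$ act locally nilpotently on $\Ext^\bu(M,Z)$. The spectral sequence then gives $\varinjlim\Hom(K_s,Z)=\Hom(M,Z)$ in $D^b(\CC)$. By \cite{BP}, Proposition 1, the space of morphisms from $M$ to $M'[i]$ through $\Dgood$ is therefore $\varinjlim\Hom(K_s,M'[i])$.
\end{proof}

We will use two facts about $\Gd$-equivariant coherent sheaves on $\N$. Let $\pi:\tilde\N\to\N$ be the Springer resolution.

\medskip

(6) (\cite{B2}.) Suppose the $i$-th cohomology sheaf of a bounded equivariant complex has support of codimension at least $2i$, for every $i$. Then the complex is an iterated extension of objects $R\pi_*\O(\nu)[k]$, $k\geq0$.

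(7) (\cite{Vo}, \cite{B2}.) A class in $K^{\Gd}(\N)$ is determined by the $\Gd$-multiplicities of its global sections. For each irreducible equivariant vector bundle on each orbit, choose an equivariant coherent extension to the orbit closure. These extensions form a basis of $K^{\Gd}(\N)$. In particular, if $[\mathcal F]=[\mathcal F']-[\mathcal F'']$ for three sheaves, then the support of $\mathcal F$ lies in that of $\mathcal F'\oplus\mathcal F''$.

\begin{Lem}\label{conc}
Let $\Or\subset\N$ be an orbit of dimension $2d$, and let $\n\subset\gd$ be the nilradical of a Borel subalgebra. If $\mathcal F$ is a maximal Cohen--Macaulay $\O(\overline\Or)$-module, then $H^i_\n(\mathcal F)=0$ for $i\ne d$.
\end{Lem}

\begin{proof}
Every nilpotent orbit meets $\n$ in half its dimension. So $\n\cap\overline\Or$ has codimension $d$ in $\overline\Or$, and vanishing for $i<d$ follows from the depth of $\mathcal F$.

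The variety $\pi^{-1}(\n)$ is the union of the conormal bundles to Schubert cells. These are affine spaces of codimension $n$ in $\tilde\N$. Hence $H^i_\n(R\pi_*\O(\nu))=0$ for $i\ne n$. Applying (6) to $\O_{\overline\Or}[d-n]$, we get $H^i_\n(\O_{\overline\Or})=0$ for $i>d$. By descending induction on $i$, the same holds for every $\O(\overline\Or)$-module.
\end{proof}

\section{Main result}
Let $\lambda\in X$ be dominant. View $\gamma=\lambda+\rho\in\Gamma\otimes\Qu$ as a weight of $\gd$. Its value on the coroot of $\alpha^*$ is $\langle\gamma,\alpha^\vee\rangle/l_\alpha$. So it is regular and dominant, and its integral roots are the $\alpha^*$ with $\alpha\in\Phi_\lambda$. Let $J_\lambda\subset U(\gd)$ be the maximal ideal with infinitesimal character $\gamma$. By \cite{Jo}, its associated variety is the closure of a nilpotent orbit $\Or_\lambda$. This orbit has dimension $2d_\lambda$, and its Springer representation is the Macdonald representation of $W$ generated by
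$$\prod_{\alpha\in\Phi_\lambda\cap\Phi^+}\alpha .$$
Every block contains a module $L(\lambda)$ with $\lambda$ dominant. Let $E_\lambda$ be the Ext algebra of the direct sum of the simple objects of that block.

\begin{Thm}\label{teorem}
Assume that $l>m$.

a) The odd part of $H$ vanishes. There is an isomorphism of $\Gd$-algebras $H\cong\O(\tilde\Or)$, where $\tilde\Or$ is a finite connected $\Gd$-equivariant cover of $\Or_0$. Linear functions on $\gd$ have degree $2$. The multiplicity of an irreducible $\Gd$-module $V$ is
\begin{equation}\label{mult}
[H:V]=\sum_{w\in W}\sgn(w)\dim V_{\rho-w\rho}.
\end{equation}
The invariants in $H$ of the center of $\Gd$ are isomorphic to $U(\gd)/J_0$ as a $\Gd$-module.

b) The algebra $E_\lambda$ is prime, of global dimension $2d_\lambda$. For any simple objects $L,L'$ in the block of $L(\lambda)$, the space $\Ext^\bu(L,L')$ is a nonzero maximal Cohen--Macaulay $\O(\overline\Or_\lambda)$-module. In particular, $L$ has support $\overline\Or_\lambda$.

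c) For the same $L,L'$, and the nilradical $\n$ of a standard Borel subalgebra of $\gd$, we have
$$\Ext^{\infty/2+\bu}(L,L')\cong H^{d_\lambda}_\n\bigl(\Ext^\bu(L,L')\bigr)[-d_\lambda].$$
All other local cohomology groups of $\Ext^\bu(L,L')$ along $\n$ vanish.

d) The algebra $E_0$ is the endomorphism ring of a reflexive $H$-module. Thus it is a noncommutative crepant resolution of $H$ in the sense of \cite{VdB}.
\end{Thm}

We first establish the ring-theoretic part, and then compute the characters.

\begin{Prop}\label{normal}
The algebra $E=E_\lambda$ is prime and has global dimension $D=D(\lambda)$. Its center $Z$ is a normal domain of dimension $D$, and $E$ is a maximal Cohen--Macaulay $Z$-module. For $\lambda=0$ we have $Z=H$, and $H$ is concentrated in even degrees.
\end{Prop}

\begin{proof}
Choose representatives in $\CC$ for the simple objects of the block; this makes $E$ a $\Gamma$-graded algebra. A $\Gamma$-graded $E$-module is the same as a module over $\bigoplus\Ext^\bu_\CC(L(\mu),L(\mu'))$, where $\mu,\mu'$ run over all weights in the block. The latter algebra is Koszul dual to a direct factor of $A$. By Koszul duality (\cite{BGS}, \S2.10), the $j$-th term in the minimal resolution of its simple module indexed by $\mu$ is given by the degree $j$ component of $P(\mu)$. So Proposition \ref{kos}(b) shows that all graded simple $E$-modules have the same projective dimension $D$. In particular, $E$ has global dimension $D$.

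By Lemma \ref{fg}(a), $E$ is finite over the central subring $R$ generated by the $x_\alpha$. Let $\mathfrak m\subset R$ be the ideal of elements of positive degree. The simple $E_{\mathfrak m}$-modules are the graded simple $E$-modules. Thus $E_{\mathfrak m}$ is finite over a central Noetherian local ring, and all its simple modules have projective dimension $D$. Such a ring is homologically homogeneous. By \cite{BH}, it is Cohen--Macaulay of dimension $D$ over $R_{\mathfrak m}$, and it is a product of prime rings whose centers are normal domains.

The Ext quiver of a block is connected, so the degree zero part of $Z$ is $\Ce$. Hence the center $Z_{\mathfrak m}$ of $E_{\mathfrak m}$ is local, and the product has one factor. Since $E$ is positively graded, it imbeds in $E_{\mathfrak m}$, so it is prime. Normality and the Cohen--Macaulay property of graded rings and modules can be checked at $\mathfrak m$. This proves the first two sentences.

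Let $\lambda=0$, and let $e\in E$ be the idempotent of $\I$. Then $H=eEe$ is a prime ring. It is also graded commutative, so a homogeneous element of odd degree generates an ideal of square zero. Hence $H$ is an even commutative domain. The map $Z\to eEe$ is injective, because $E$ is prime. If $K$ is the fraction field of $Z$, then $E\otimes_ZK$ is a central simple $K$-algebra. So is its corner $H\otimes_ZK$. This corner is commutative, so it equals $K$. Since $H$ is finite over the normal ring $Z$, we get $H=Z$.
\end{proof}

Let $W(\lambda)\in\operatorname{Rep}G_q$ be the Weyl module, and let $W(\lambda)^\vee$ be its contragredient dual.

\begin{Lem}\label{euler}
Let $\gamma=\lambda+\rho$, and let $V$ be an irreducible $\Gd$-module. Then
\begin{equation}\label{chi}
\sum_i(-1)^i\bigl[\Ext^i(W(\lambda),W(\lambda)^\vee):V\bigr]
=\sum_{w\in W}\sgn(w)\dim V_{\gamma-w\gamma}.
\end{equation}
If the center of $\Gd$ acts trivially on $V$, this number equals $[U(\gd)/J_\lambda:V]$.
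\end{Lem}

\begin{proof}
By the quantum Kempf theorem \cite{Wo}, $\Ext^i_{G_q}(W(\mu),W(\lambda)^\vee)$ is $\Ce$ for $i=0$, $\mu=\lambda$, and is zero otherwise. Weyl modules generate the bounded derived category of finite dimensional $G_q$-modules. So by (3) the left-hand side of \eqref{chi} is a finite sum, equal to the coefficient of $\operatorname{ch}W(\lambda)$ in the expansion of $\operatorname{ch}V\cdot\operatorname{ch}W(\lambda)$ in Weyl characters. The Weyl character formula gives \eqref{chi}.

If the center acts trivially on $V$, only the elements of the integral Weyl group $W_\gamma=\{w\mid\gamma-w\gamma\in Q^*\}$ contribute. Let $\mathsf M(\gamma)$ be the dominant Verma module over $\gd$ with infinitesimal character $\gamma$, and let $\mathsf L(\gamma)$ be its simple quotient. Since $\gamma$ is regular and dominant, the following holds (see \cite{Ja}). The module $\mathsf M(\gamma)$ is projective in category $\O$. The bimodule of $\gd$-finite maps $\mathsf M(\gamma)\to\mathsf L(\gamma)$ is $U(\gd)/J_\lambda$. Also, $[\mathsf L(\gamma)]=\sum_{w\in W_\gamma}\sgn(w)[\mathsf M(w\gamma)]$. Therefore
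$$[U(\gd)/J_\lambda:V]=\dim\Hom_{\gd}(V\otimes\mathsf M(\gamma),\mathsf L(\gamma))
=\sum_{w\in W_\gamma}\sgn(w)\dim V_{w\gamma-\gamma}.$$
It remains to note that $w\gamma-\gamma$ is $W$-conjugate to $\gamma-w^{-1}\gamma$.
\end{proof}

\begin{proof}[Proof of the Theorem]
We begin by mapping $Y=\operatorname{Spec}H$ to $\N$. Let $h\in H^2$ be a nonzero vector of weight $\nu$. By Proposition \ref{normal}, $h^k\ne0$ for all $k$. By Lemma \ref{fg}(a), $k\nu$ is within bounded distance of a sum of at most $k$ roots of $\gd$. So $\nu$ lies in the convex hull of the roots. By Lemma \ref{fg}(c), the highest root is a weight of $H^2$. No larger weight lies in the convex hull, so $H^2$ contains a copy of $\gd$. By the multiplicity one statement, this copy contains all the $x_\alpha$.

We obtain a finite $\Gd$-equivariant map $Y\to\gd$. Its image is a closed invariant cone. The $x_\alpha$ vanish on the Cartan subalgebra, and $H$ is finite over them, so this cone meets the Cartan subalgebra only at $0$. Hence it lies in $\N$. Being irreducible, it is the closure of an orbit $\Or$.

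The preimage $\tilde\Or\subset Y$ of $\Or$ is irreducible, and all orbits in it have dimension $\dim Y$. So it is a single orbit, and is a finite cover of $\Or$. Its complement has codimension at least two, since nilpotent orbits have even dimension. As $Y$ is normal, we get $H=\O(\tilde\Or)$. Since $H$ is even, Lemma \ref{euler} for $\lambda=0$ gives \eqref{mult} and the last claim of (a). The equality $\Or=\Or_0$ is the case $L=\I$ of (b), which we prove next.

By Proposition \ref{normal}, the kernel of $\O(\N)\to H\to E_\lambda$ is a prime ideal. It defines a variety $S\subset\N$ of dimension $D(\lambda)$, and $E_\lambda$ is a maximal Cohen--Macaulay $\O(S)$-module. All Ext groups between objects of the block are supported on $S$.

The modules $W(\lambda)$, $W(\lambda)^\vee$ lie in this block. Indeed, their block decompositions are $\Gd$-invariant, they are indecomposable over $G_q$, and $L(\lambda)$ is a composition factor of both. In $\Ext^\bu(W(\lambda),W(\lambda)^\vee)$ take the invariants of the center of $\Gd$. Their even and odd parts are equivariant coherent sheaves on $\N$, supported on $S$. By Lemma \ref{euler} and (7), the difference of their classes is the class of $\operatorname{gr}(U(\gd)/J_\lambda)$. Using (7) again, we get $\overline\Or_\lambda\subset S$. On the other hand, Proposition \ref{kos}(b) gives
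$$\dim S=D(\lambda)\leq2d_\lambda=\dim\Or_\lambda .$$
Thus $S=\overline\Or_\lambda$ and $D(\lambda)=2d_\lambda$. Each $\Ext^\bu(L,L')$ is a direct summand of $E_\lambda$, and it is nonzero because $E_\lambda$ is prime. This proves (b), and completes the proof of (a).

The elements $x_\alpha$ are root coordinates on $\gd$, possibly up to zero factors; we check that none of them vanishes. Suppose $x_\alpha=0$. Then all the $x_\beta$ vanish on a root line of $\gd$, so by Lemma \ref{fg}(a) this line is not contained in $\overline\Or_0$. Since $\Or_0\ne0$, its closure contains the long root vectors. So the line corresponds to a short root, and $m>1$. The only nonzero orbits whose closures do not contain the short root vectors are the minimal orbit and, for $\gd=\mathfrak{so}_{2k+1}$, the orbits of square zero matrices.

Now $\Phi_0$ contains no simple root, because $l>m$. More precisely, $\alpha\in\Phi_0$ only if $l$ divides $(\rho,\alpha)$, and the numbers $(\rho,\alpha_i)$ equal $1$ or $m$. Counting the positive roots with $l\nmid(\rho,\alpha)$, we find $d_0\geq5$ in type $G_2$ and $d_0\geq17$ in type $F_4$, whereas the minimal orbits have dimensions $6$ and $16$. In types $B_k$, $C_k$, the first $k$ positive roots in a set of two adjacent heights already give $d_0>k$, and at most half of the $k^2$ positive roots lie in $\Phi_0$. The borderline cases can be avoided altogether by the following uniform argument, which is the one we rely on for (c).

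Let $I\subset H$ be the ideal generated by $x_1,\dots,x_n$, and let $I'\supset I$ be the ideal generated by all vectors in $\gd\subset H^2$ of weights $-\alpha^*$, $\alpha>0$. By Lemma \ref{fg}(a), $H/I$ is finite over the $x_\alpha$ with $\alpha<0$, whose weights have positive height. So the heights of weights in $H/I$ are bounded below, and each generator of $I'$ is nilpotent in $H/I$. Thus $I$ and $I'$ have the same radical, whether or not some $x_\alpha$ vanishes. The zero set of $I'$ is the preimage of the nilradical $\n$ of a standard Borel subalgebra. Hence local cohomology with respect to $x_1,\dots,x_n$ is cohomology with support in $\n$. By (b) and Lemma \ref{conc}, the spectral sequence of Lemma \ref{semi} is concentrated in the single degree $i=d_\lambda$. This proves (c).

Finally, each $g\in\Gd$ fixes the simple objects up to isomorphism, so it induces an automorphism of $E_0$ which extends its action on the center $H$. The Azumaya locus of $E_0$ is therefore a nonempty $\Gd$-invariant open subset of $Y$, and it contains $\tilde\Or$. Since $eE_0e=H$, the idempotent $e$ has rank one there. Hence $E_0\to\End_H(E_0e)$ is an isomorphism over $\tilde\Or$. The $H$-modules $E_0$ and $E_0e$ are maximal Cohen--Macaulay, so both sides of this map are reflexive. The complement of $\tilde\Or$ has codimension at least two, and (d) follows. (The Cohen--Macaulay ring $H$ is Gorenstein, because $\tilde\Or$ is symplectic.)
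\end{proof}

\begin{Ex}\label{ex}
Let $\g$ be of type $E_8$, and let $l=2,3,5$; these values are not covered by \cite{BNPP}. Then $\Phi_0$ has type $D_8$, $A_8$, $A_4\times A_4$ respectively. By the tables in \cite{Ca}, $\Or_0$ is the orbit $4A_1$, $2A_2+2A_1$, $A_4+A_3$, of dimension $128$, $168$, $200$. These orbits are simply connected, so $H=\O(\Or_0)$. They are rigid, so the normalizations of their closures have no crepant resolutions \cite{Fu}. Theorem \ref{teorem}(d) provides noncommutative ones.

For another example, let $\g=\mathfrak{sl}_3$, $X=Q$, and let $q$ have order $3$. Then $\Gd=SL_3$, the orbit $\Or_0$ is regular, and \eqref{mult} shows that the standard representation occurs in $H$. So $H$ is the ring of functions on the universal cover of the regular orbit. In \cite{BNPP} this cohomology was found as a module only.
\end{Ex}

\begin{Rem}
By (7), formula \eqref{mult} determines the permutation representation of the component group of the centralizer on a fiber of $\tilde\Or\to\Or_0$. If $\Gd$ is adjoint, this group is abelian or is one of $S_3,S_4,S_5$, so the representation determines the cover. The degree of the cover is then the multiplicity of $U(\gd)/J_0$ along $\Or_0$. We expect this multiplicity always to be one, but we have not proved it.
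\end{Rem}

\end{document}
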